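\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Rey}{\mathrm{Re}}
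\newcommand{\lin}{\mathrm{lin}}
\newcommand{\adv}{\mathrm{adv}}

\begin{document}

\title{Thin viscous vortex rings with arbitrary cores\\ relax to the Kelvin--Saffman ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study axisymmetric Navier--Stokes flows without swirl whose initial vorticity
is a thin ring of one sign. Nothing is assumed about the shape of the core: we
only require an upper bound on the potential vorticity and a lower bound on the
energy. We prove that the core becomes Gaussian and that the ring acquires the
Kelvin--Saffman speed, additive constant included. The estimates are uniform in
the Reynolds number and hold until the thickness of the ring is a fixed fraction
of its radius. The range of times in which we obtain the speed is optimal for
this class of data. The approximation theorem of Gallay and \v{S}ver\'ak for a
circular filament follows as a limiting case. The proof uses a nonlinear
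functional built from the energy and the $L^p$ norms, $1<p<2$, whose evolution
is controlled by the logarithmic Sobolev inequality.
\end{abstract}

\section{Introduction and main result}\label{sec1}

An axisymmetric flow without swirl in $\R^3$ is described by the azimuthal
component $\omega$ of its vorticity. This is a function of $x=(r,z)$ in the
half-plane $\Omega=\{r>0\}$, which we equip with the measure $\dd x=\dd r\dd z$.
For a fluid of viscosity $\nu>0$ it solves
\begin{equation}\label{NS}
  \partial_t\omega+\partial_r(u_r\omega)+\partial_z(u_z\omega)
  =\nu\Bigl(\partial_r^2\omega+\partial_z^2\omega+\partial_r\frac{\omega}{r}\Bigr),
  \qquad \omega|_{t=0}=\omega_0,
\end{equation}
where $u$ is given by the Biot--Savart law. Kelvin found that a ring of
circulation $\Gamma$, radius $r_0$ and thickness $d\ll r_0$ travels at the speed
$\frac{\Gamma}{4\pi r_0}(\log\frac{8r_0}{d}-C)$. The constant $C$ depends on the
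core, and equals $\frac14$ for a uniform disk of radius $d$. Saffman \cite{Sa}
computed it for the Gaussian core
$\mathsf g_\tau(x)=(4\pi\tau)^{-1}e^{-|x|^2/(4\tau)}$, and obtained the
{\em Kelvin--Saffman formula}
\begin{equation}\label{KS}
  V=\frac{\Gamma}{4\pi r_0}\Bigl(\log\frac{8r_0}{\sqrt\tau}-\frac32\log2
  -\frac12(1-\gamma_E)\Bigr),
\end{equation}
in which $\gamma_E$ is Euler's constant.

Gallay and \v{S}ver\'ak \cite[Theorem~1.1]{GS} justified \eqref{KS}, with
$\tau=\nu t$, for the filament $\omega_0=\Gamma\delta_{(r_0,0)}$. Let
$\Rey=\Gamma/\nu$ and $T_\adv=r_0^2/\Gamma$, and let $\omega_\lin$ solve
\eqref{NS} with $u=0$. They show that, for some small $\sigma>0$ and all large
$\Rey$,
\begin{equation}\label{GSest}
  \int_\Omega\Bigl|\omega(r,z,t)-\omega_\lin\Bigl(r,z-\int_0^tV,t\Bigr)\Bigr|\dd x
  \le K\Gamma\Bigl(\frac{\sqrt{\nu t}}{r_0}\Bigr)^{1-3\sigma},
  \qquad 0<t<T_\adv\Rey^\sigma.
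\end{equation}
Their proof is perturbative, and uses that a filament produces a core which is
Gaussian from the start. The core of a general thin ring may be far from
circular, or consist of several pieces. It makes about $\Rey$ turns before
viscosity acts at the scale of the core, and it may shed vorticity in the
meantime. Our purpose is to show that \eqref{KS} describes all such rings, however
large $\Rey$ is.

\begin{df}\label{ringdef}
Let $\omega_0\ge0$, $\Gamma=\int\omega_0\dd x$ and
$\Gamma r_0^2=\int r^2\omega_0\dd x$, with $0<\Gamma,r_0<\infty$. We call
$\omega_0$ a {\em ring of thickness $d$ and defect $M$} if
\begin{equation}\label{class}
  \frac{\omega_0}{r}\le\frac{\Gamma}{16\pi r_0d^2},\qquad
  \int_{\R^3}|u_0|^2\ge\Gamma^2r_0\Bigl(\log\frac{r_0}{d}-M\Bigr).
\end{equation}
\end{df}

The factor $16\pi$ is only a normalization of $d$. Any $\omega_0$ supported in a
disk of radius $\rho_0\ll r_0$, with $0\le\omega_0\le A\Gamma/\rho_0^2$,
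satisfies \eqref{class} with $d=\rho_0/\sqrt{32\pi A}$ and $M=\frac12\log A+C$.
The definition also allows for vorticity far from the core. We set
\begin{equation}\label{param}
  \tau=d^2+\nu t,\qquad \epsilon(t)=\frac{\sqrt\tau}{r_0},\qquad
  \theta(t)=\frac{\log\epsilon(t)}{\log\epsilon(0)},
\end{equation}
and we define $V(t)$ by \eqref{KS} with this value of $\tau$.

\begin{thm}\label{main1}
For every $M>0$ there are positive constants $K,\kappa,\epsilon_*$ with the
following property. Let $\nu>0$, let $\omega_0$ be a ring of thickness
$d<\epsilon_*r_0$ and defect $M$, and define $T$ by $\epsilon(T)=\epsilon_*$.
There are points $\bar x(t)\in\Omega$ and a continuous function $a(t)$, of class
$C^1$ for $t>0$, such that the solution of \eqref{NS} satisfies for $0<t\le T$
\begin{align}
  \int_\Omega\bigl|\omega(x,t)-\Gamma\mathsf g_\tau(x-\bar x(t))\bigr|\dd x
  &\le K\Gamma\,(\epsilon+\theta^\kappa),\label{m1}\\
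  |\bar x(t)-(r_0,a(t))|&\le Kr_0\,(\epsilon^2+\theta^{2\kappa}),\label{m2}\\
  |\dot a(t)-V(t)|&\le K\,\frac{\Gamma+\nu}{r_0}
  \Bigl(\epsilon^2\log\frac1\epsilon+\theta^{2\kappa}\Bigr).\label{m3}
\end{align}
Moreover
\begin{equation}\label{m4}
  \int_0^T\Bigl(\int_\Omega\bigl|\omega(x,t)-\Gamma\mathsf g_\tau(x-\bar x(t))\bigr|
  \dd x\Bigr)^2\,\frac{\nu\dd t}{d^2+\nu t}\le K\Gamma^2.
\end{equation}
\end{thm}

No relation between $d$ and $\nu$ is assumed. At any fixed value of
$\nu t/r_0^2$ we have $\theta\to0$ as $d\to0$, so the initial core is forgotten,
uniformly in $\Rey\ge1$. Estimate \eqref{m4} describes the earlier times too.
It shows that the core comes within a given distance of the Gaussian after a
bounded multiple of its own diffusion time $d^2/\nu$, and that the times at which
it is farther away have bounded measure in the variable $\log\tau$. By
\eqref{m3}, the speed is $V+O(\Gamma/r_0)$ at all times and $V+o(\Gamma/r_0)$
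when $\epsilon,\theta\to0$. The last condition cannot be weakened.

\begin{prop}\label{sharp}
There is $M>0$ such that, for every $\lambda\in(0,1)$, one can find rings of
defect $M$ with $\Gamma=r_0=1$, $d\to0$ and $\nu=d^3$, having the following
properties on the time interval where $d^\lambda\le\epsilon\le2d^\lambda$. The
mean value of $V-\dot a$ tends to $\lambda/(4\pi)$, and the left-hand side of
\eqref{m1} is at least $1/(2|\log d|)$.
\end{prop}

On that interval $\theta\to\lambda$. Its length tends to infinity, so the
conclusion does not depend on the choice of $a$ within a bounded distance of the
core. If the core is initially circular, on the other hand, the whole transition
to the Gaussian can be described.

\begin{thm}\label{main2}
Let $\varpi$ be a compactly supported, radial, nonincreasing probability density
on $\R^2$, dilated so that $\|\varpi\|_\infty<1/(16\pi)$. Let
$\varpi_t=\mathsf g_{\nu t}*d^{-2}\varpi(\cdot/d)$ and
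$\omega_0=\Gamma\varpi_0(\cdot-x_0)$ with $x_0\in\Omega$. Then
\begin{align*}
  &\int_\Omega|\omega(x,t)-\Gamma\varpi_t(x-\bar x(t))|\dd x=o(\Gamma),\\
  &\dot a(t)=\frac{\Gamma}{4\pi r_0}\Bigl(\iint\log\frac{8r_0}{|x-x'|}\,
  \varpi_t(x)\varpi_t(x')\dd x\dd x'-\frac12\Bigr)+o\Bigl(\frac{\Gamma+\nu}{r_0}\Bigr)
\end{align*}
as $\epsilon(t)\to0$, uniformly in $\Gamma,r_0,d,\nu$ and $t>0$.
\end{thm}

For a uniform disk this speed passes from Kelvin's value to Saffman's. Letting
$d\to0$ in Theorem~\ref{main1} we obtain the case of a filament.

\begin{cor}\label{filament}
Let $\omega_0=\Gamma\delta_{(r_0,0)}$, $\Rey\ge1$ and $d=0$ in \eqref{param}.
There are absolute constants $K,\epsilon_*$ and an absolutely continuous function
$a$ with $a(0)=0$ such that, while $\epsilon\le\epsilon_*$, the solution given by
\cite{FS,GS2} satisfies
\[
  \int_\Omega|\omega(r,z,t)-\omega_\lin(r,z-a(t),t)|\dd x\le K\Gamma\epsilon,\qquad
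  |\dot a-V|\le K\frac{\Gamma}{r_0}\,\epsilon^2\log\frac1\epsilon\quad\hbox{a.e.}
\]
In particular \eqref{GSest} holds for every $\sigma\in(0,\frac13)$, with constants
depending on $\sigma$.
\end{cor}

Rings with general cores were studied by Benedetto, Caglioti and Marchioro
\cite{BCM} for $\nu=0$, and in \cite{BM,BuCM} for a viscosity so small that the
core barely diffuses during the time considered. That time is of order
$T_\adv/\log(r_0/d)$, and only the leading term of the speed is obtained. Guo,
Jeong and Zhao \cite{GJZ} recently treated the Euler equation for all times, in
essentially the class \eqref{class}, and found the speed up to $O(\Gamma/r_0)$.
As they point out, this error is unavoidable without viscosity. The expansion
method of \cite{GS} has been carried to times $T_\adv\Rey^\sigma$, $\sigma<1$,
for planar configurations of point vortices \cite{DG,ZZ,DD}. We are not aware of
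an earlier result on the relaxation of a general ring that is uniform in $\Rey$.

\subsection{Main ideas of the proof of Theorem~\ref{main1}}

In the plane, a positive vortex relaxes to a Gaussian at a rate independent of
$\Rey$ \cite{GW}. That argument needs the second moment of the vorticity, which
is an invariant of the planar Euler equation. A ring has no such invariant. Since
any quantity not conserved by the Euler flow brings a factor $\Rey$ into the
estimates, we use only the energy, the impulse, and integrals of functions of
$\omega/r$.

That the energy and the impulse confine most of the vorticity is known from
\cite{BCM,GJZ}. The use of Arnold's energy--Casimir method for viscous vortices
is due to Gallay and \v{S}ver\'ak \cite{GS3,GS}, and we rely on their coercivity
theorem for the second variation at the Gaussian. Far from the Gaussian we need a
nonlinear functional. The relevant Casimir function is a superposition of the
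powers $y^p$, $1<p<2$, and we replace it by a superposition of squared $L^p$
norms. The logarithmic Sobolev inequality compares the time derivative of such a
norm with its derivative in $p$. This is the argument of Gross \cite{Gr}, applied
to planar vorticity by Carlen and Loss \cite{CL}. After integration in $p$, the
boundary term at $p=2$ cancels the dissipation of energy.

The main difficulty comes from the vorticity outside the core. Suppose that it
carries a small fraction $n$ of the circulation. The core is then weaker and
dissipates less, which contributes $-n$ to the derivative of the functional. But
the lost vorticity may approach the axis. It then gives its impulse to the core,
which costs $n/4$, and it hardly diffuses on the relevant scale, which costs up
to $n\log2$. The proof closes because
\[
  \tfrac14+\log2<1.
\]
Finally, the speed is deduced from the energy, as in \cite{Sa}. We use a localized
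center whose weight cancels the effect of an elliptical deformation of the core.

\subsection{Comments on what remains open}

We do not know whether the left-hand side of \eqref{m1} is small at {\em every}
time with $d^2\ll\nu t\ll r_0^2$. For general cores we prove this when
$\theta\ll1$, and otherwise outside the exceptional set allowed by \eqref{m4}.
The exponent $\kappa$ is small, whereas Proposition~\ref{sharp} only shows that
$2\kappa\le1$. Our estimates are in $L^1$, and do not contain the weighted,
higher order expansion of \cite[Theorem~2.6]{GS}.

\section{Preliminaries and sketch of the proof}\label{sec2}

\subsection{Formulation of the problem}

By scaling we assume that $\Gamma=r_0=1$. Under \eqref{class} we have
$u_0\in H^1(\R^3)$. The solution is global and $\omega\in C([0,\infty),L^1(\Omega))$.
For $t>0$ the function $\omega/r$ is smooth, positive and real analytic in space,
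and it solves $(\partial_t+u\cdot\nabla)\frac\omega r=\nu(\Delta_{\R^3}+\frac2r\partial_r)\frac\omega r$.
We also have \cite{FS,GS1}
\begin{equation}\label{basic}
  \int\omega\dd x\le1,\qquad\int r^2\omega\dd x=1,\qquad
  \frac\omega r\le\min\Bigl(\frac1{16\pi d^2},\frac{C}{(\nu t)^{3/2}}\Bigr).
\end{equation}
The velocity is $u=r^{-1}(-\partial_z\Psi,\partial_r\Psi)$, where
$2\pi\Psi(x)=\int\cK(x,x')\omega(x')\dd x'$ and
\[
  \cK(x,x')=\sqrt{rr'}\,F(\delta^2),\qquad\delta=\frac{|x-x'|}{\sqrt{rr'}}.
\]
The function $F$ is positive. By \cite[Sections~2.1, 3.1 and 3.7]{GS}, both
$F(\delta^2)-\log_+\frac1\delta$ and $\delta^2F'(\delta^2)$ are bounded, and for
$\delta\le1$
\begin{equation}\label{Fexp}
  F(\delta^2)=\Bigl(1+\frac{3\delta^2}{16}\Bigr)\log\frac8\delta-2+O(\delta^2),\qquad
  \delta^2F'(\delta^2)=-\frac12+O\Bigl(\delta^2\log\frac8\delta\Bigr).
\end{equation}
We write $E=\int_{\R^3}|u|^2=\iint\cK\,\omega\,\omega'$ and $c_0=\log8-2$.

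\subsection{Self-similar variables}

We use $\tau=\epsilon^2\ge\tau_0=d^2$ as time variable, and set
$\beta=\log(1/\epsilon)$ and $\beta_0=\log(1/d)$. Let $\bar x=(R,\bar z)$ be a
measurably chosen maximum point of $\mathsf g_\tau*\omega$, and define
\[
  X=\frac{x-\bar x}{\epsilon},\quad\rho=|X|,\quad\eta=4\pi\tau\,\omega,\quad
  f=\frac\eta r,\quad G=e^{-\rho^2/4},\quad G_b=G(\cdot-b).
\]
From now on $\dd X$ is the Lebesgue measure {\em divided by $4\pi$}, the norms
$\|\cdot\|_p$ refer to it, and $\nabla=\nabla_X$. We extend $\eta$ by zero, and we
put $\dd\sigma=r\dd X$. Thus $\omega\dd x=\eta\dd X=f\dd\sigma$ and
$\int G^p\dd X=1/p$. By \eqref{basic},
\begin{equation}\label{fsup}
  f\le\min\bigl(\tau/(4\tau_0),\,C/\epsilon\bigr).
\end{equation}
The choice of $\bar x$ gives
\begin{equation}\label{center}
  \int\eta\,\nabla G\dd X=0,\qquad\|\eta-G\|_1\le C\inf_b\|\eta-G_b\|_1.
\end{equation}
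Indeed $\int G_bG_{b'}\dd X=\frac12e^{-|b-b'|^2/8}$. If $\|\eta-G_b\|_1$ is small,
maximality forces $b$ to be small, and the first relation then gives
$|b|\le C\|\eta-G_b\|_1$.

The energy identity and the equation for $\omega/r$ read
\begin{equation}\label{laws}
  \tau\partial_\tau E=-\int r^2f^2\dd\sigma,\qquad
  \tau\partial_\tau\int\varphi(f)\dd\sigma\le\int\Bigl(f\varphi'(f)-\varphi(f)
  -\varphi''(f)|\nabla f|^2\Bigr)\dd\sigma.
\end{equation}
Here $\varphi$ is convex, $\varphi'$ is absolutely continuous and
$\varphi(0)=\varphi'(0)=0$. We have dropped the term
$-\frac1{2\pi}\int\varphi(f)|_{r=0}\dd z$. The Reynolds number does not appear in
\eqref{laws}.

\subsection{The functional}

Let $l=\log|X-X'|$ and $L(h)=\iint l\,h(X)h(X')\dd X\dd X'$. One has
$L(G)=\frac32\log2-\frac12\gamma_E>c_0$. We define the energy defect
\begin{equation}\label{Ddef}
  \cD=\beta+c_0-L(G)-E,\qquad\hbox{so that}\qquad4\pi V=E+\tfrac32+\cD.
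\end{equation}
We truncate $f$ slightly above the maximum of $G$:
\[
  \Lambda=\tfrac{21}{20},\qquad\bar f=\min(f,\Lambda),\qquad g=f-\bar f.
\]
The value of $\Lambda$ is such that $\frac34-\Lambda\log2>\frac1{50}$. For
$p\in[1,2]$ we always write $q=p-1$, and we set
\[
  N_p=\int(\bar f^p+p\Lambda^qg)\dd\sigma,\qquad
  S=\int_{f>\Lambda}\Bigl(f\log\frac f\Lambda-g\Bigr)\dd\sigma,\qquad
  \sA_p(N)=\frac{(pN)^{2/p}-1}{2}.
\]
The function $\sA_p$ is convex and increasing, and $\sA_p(N)\ge N-1/p$ with
equality if $p=2$. Let $A_p=\sA_p(N_p)$. If a prime denotes the derivative in $p$,
\begin{equation}\label{Aprime}
  A_p'=(pN_p)^{2/p-1}\bigl(N_p'+\vartheta_p(N_p)\bigr),\qquad
  \vartheta_p(N)=\frac Np\bigl(1-\log(pN)\bigr).
\end{equation}
With $p_0=1+\epsilon$, our functional is
\begin{equation}\label{Gdef}
  \cG=\cF+\alpha(\cA+S),\qquad\cF=\cD+\int_{p_0}^2\frac{A_p}{pq}\dd p,\qquad
  \cA=\int_{p_0}^2\frac{|A_p|}{pq}\dd p.
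\end{equation}
The small absolute constant $\alpha>0$ is fixed in Section~\ref{ssec42}. At time
$\tau_0$ we have $f\le\frac14$, hence $S=0$ and $N_p\le4^{-q}\le1/p$. Therefore
$\cG(\tau_0)\le\cD(\tau_0)\le M$.

Until Section~\ref{ssec44} we work on an interval $[\tau_0,\tau_1]$ on which
\begin{equation}\label{boot}
  \epsilon\le\epsilon_*,\qquad\cD\le M_1,\qquad S\le M_1,\qquad
  \hbox{where }M_1=3(M+2)/\alpha.
\end{equation}
Constants $C,c>0$ depend only on $M$, and $\epsilon_*$ is small depending on $M$.
We write $o(1)$ for a quantity bounded by a function of $M$ and $\epsilon$ that
vanishes as $\epsilon\to0$. In Section~\ref{sec3} we deduce from \eqref{boot} that
there is a core. In Section~\ref{sec4} we show that $\cG$ controls its distance to
the Gaussian, and that $\cG$ decays up to small errors. This closes \eqref{boot}.

\subsection{Four planar lemmas}

The first lemma is the stability theorem of Dolbeault, Esteban, Figalli, Frank
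and Loss \cite[Corollary~1.2]{DEFFL} for the Gaussian logarithmic Sobolev
inequality, written in Euclidean form and rescaled.

\begin{lem}\label{LSI}
There is $c>0$ such that, for $p\in[1,2]$, $v\in H^1(\R^2)$ and $N=\|v\|_2^2$,
\[
  Q_p(v):=\frac4p\|\nabla v\|_2^2-\int v^2\log v^2\dd X-2N+N\log(pN)
  \ge c\inf_{\gamma\in\R,\,b\in\R^2}\|v-\gamma G_b^{p/2}\|_2^2.
\]
\end{lem}

The other three lemmas are proved in Appendix~\ref{secA}. Related variational
properties of planar vortices are studied in \cite{GS3}. We denote by $h^*(s)$,
$s>0$, the decreasing rearrangement of $h$ with respect to $\dd X$, and we put
$k_h(s)=\int_0^sh^*$.

\begin{lem}\label{positive}
If $h\ge0$ is bounded and compactly supported, and $\|h\|_1=1$, then
\[
  \cF_0(h):=L(h)-L(G)+\int_1^2\frac{\sA_p(\|h\|_p^p)}{pq}\dd p\ge0.
\]
\end{lem}

\begin{lem}\label{compact}
Let $h$ and $h_j$, $j\ge1$, be nonnegative and uniformly bounded in $L^\infty$
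and in the norm $\|v\|_*=\int\log(2+\rho)|v|\dd X$. Assume that $h$ is radial and
nonincreasing, that $\|h_j\|_1\to\|h\|_1=1$, and that $\limsup k_{h_j}\le k_h$ and
$\limsup L(h_j)\le L(h)$. Then $L(h_j)\to L(h)$, and a subsequence of $h_j$
converges in $L^1$ to a translate of $h$.
\end{lem}

For $y\ge0$ and $\bar y=\min(y,\Lambda)$ we define the convex functions
\begin{equation}\label{Phidef}
  \psi_p(y)=\bar y^p+p\Lambda^q(y-\bar y)-y,\qquad
  \Phi(y)=\int_1^2\frac{\psi_p(y)}{pq}\dd p.
\end{equation}
For $y<\Lambda$ we have $\Phi''(y)=\int_1^2y^{p-2}\dd p$. In particular
$\Phi''(G)=4\rho^{-2}(e^{\rho^2/4}-1)$ is the weight used in \cite{GS3,GS}. Let
$\|v\|_\Phi^2=\int\Phi''(G)v^2\dd X$.

\begin{lem}\label{arnold}
The function $\Phi'(G)+2\int l\,G(X')\dd X'$ is constant. There are
$c_1\in(0,\frac12)$ and $C$ such that, if $\|v\|_\Phi<\infty$,
\[
  \frac12\|v\|_\Phi^2+L(v)\ge c_1\|v\|_\Phi^2-C\Bigl|\int v\dd X\Bigr|^2
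  -C\Bigl|\int v\,\nabla G\dd X\Bigr|^2.
\]
\end{lem}

\section{Localization of the vortex core}\label{sec3}

\subsection{The vorticity outside the core}

We complete $\omega\dd x$ to a probability measure $\mu$ by placing the
circulation lost on the axis at an extra point $\dagger$. There we set $r=f=0$ and
$\cK=0$, and we regard $\dagger$ as infinitely far from $\Omega$. Double integrals
without a specified measure are taken against $\mu\otimes\mu$. Since
$\int r^2\dd\mu=1$,
\begin{equation}\label{cost}
  \cD=\iint\cC-L(G),\qquad\cC=\beta\Pi+c_0-\cK,\qquad\Pi=\frac12+\frac{r^2+r'^2}{4}.
\end{equation}
Note that $\Pi-\sqrt{rr'}=\frac14(r-1)^2+\frac14(r'-1)^2+\frac12(\sqrt r-\sqrt{r'})^2$.
We define
\[
  U=\{\rho<\beta\},\quad m=\mu(U^c),\quad w=\min\bigl(\beta,\log(2+\rho)\bigr),\quad
  W=\int_{U^c}\bigl(w+\beta(r-1)^2\bigr)\dd\mu.
\]
As $w\ge\log\beta$ outside $U$, we have
\begin{equation}\label{outer}
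  \int_{U^c}(1+r^2)\dd\mu\le\frac{CW}{\log\beta}.
\end{equation}

\begin{lem}\label{local}
With $l_-=\max(-l,0)$ we have
\begin{gather}
  \int\bigl(w+\beta(r-1)^2\bigr)\dd\mu\le C,\qquad|R-1|\le C\beta^{-1/2},\qquad
  \sup_X\int_{\rho'<2\beta}l_-\dd\mu(x')\le C,\label{loc1}\\
  \frac54\int_{U^c}w\dd\mu+\frac W{25}\le\iint_{(U\times U)^c}\cC
  \le\iint_{(U\times U)^c}|\cC|\le CW.\label{loc2}
\end{gather}
\end{lem}

\begin{proof}
Let $\lambda=\log_+(\min(1,\delta)/\epsilon)\le\beta$. The bound on
$F-\log_+\frac1\delta$ gives $|\cC-\cC_0|\le\cC_1$, where
\[
  \cC_0=\beta(\Pi-\sqrt{rr'})+\sqrt{rr'}\,\lambda,\qquad
  \cC_1=C+\sqrt{rr'}\Bigl(C+\log_+\frac\epsilon\delta\Bigr).
\]
Fix $x$. On the set $\{x':\delta<\epsilon\}$ we have $r/2\le r'\le2r$ and
$|x-x'|\le2\epsilon r$, and the $\mu$-measure of this set is at most
$\min(1,4r^{-2})$. We use Young's inequality
\begin{equation}\label{young}
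  yb\le y\log_+(\gamma y)+e^b/\gamma,\qquad y,b\ge0,\ \gamma>0,
\end{equation}
with $y=f(x')$, $b=\log(\epsilon/\delta)$ and $\gamma=1+r^4$. Since
$\int f\log_+f\dd\sigma\le S+C$ and
$\int_{\delta<\epsilon}(\epsilon/\delta)\dd\sigma\le Cr^3$, we obtain
\begin{equation}\label{C1}
  \int\log_+\frac\epsilon\delta\dd\mu(x')\le C,\qquad\int\cC_1\dd\mu(x')\le C(1+r).
\end{equation}
Hence $\iint\cC_0\le C$ by \eqref{boot}. Now $\cC_0\ge\frac\beta4(r-1)^2$, and
symmetrically, and also $\cC_0\ge\Pi\lambda$. If $r'\in[\frac12,2]$, then
$\min(1,\delta)$ is comparable to $\min(1,|x-x'|)$. Choosing $x'$ such that
$\int\cC_0\dd\mu(x)\le C$, we find
\[
  |r'-1|\le C\beta^{-1/2},\qquad
  \int\Bigl(\log_+\frac{\min(1,|x-x'|)}{\epsilon}+\beta(r-1)^2\Bigr)\dd\mu(x)\le C.
\]
Half of the mass thus lies within $C\epsilon$ of $x'$, so that
$\int G\dd\mu\ge c$ by the choice of $\bar x$. A fixed amount of mass then lies
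within $C\epsilon$ of $\bar x$, and the last display forces
$|\bar x-x'|\le C\epsilon$. Together with \eqref{C1} this proves \eqref{loc1}.

By \eqref{C1} and \eqref{outer}, the integral of $\cC_1$ over $(U\times U)^c$ is
$o(W)$. The set $\{\rho'<\beta/2\}$ has measure $1-o(1)$. For $x'$ in that set
and $x\notin U$ we have $\Pi\ge\frac34-o(1)$ and $\lambda\ge w(x)-C$. We combine
the two lower bounds on $\cC_0$ with weights $\frac9{10}$ and $\frac1{10}$, and
get $2\cC_0\ge(\frac{27}{20}-o(1))w+\frac\beta{20}(r-1)^2$. This gives the lower
bound in \eqref{loc2}. The upper bound follows from \eqref{loc1} and
$\cC_0\le C(w+w'+\beta(r-1)^2+\beta(r'-1)^2)$. The latter is the triangle
inequality if $r,r'\in[\frac12,2]$, and follows from $\lambda\le\beta$ otherwise.
\end{proof}

\subsection{Expansion of the energy}

The errors due to the curvature of the ring are measured by
\[
  \sd=\int_{\rho<2\beta}(1+\rho)^3|\eta-G|\dd X,\qquad
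  \cE=\epsilon\sd+\epsilon^2\le C\epsilon\beta^3.
\]
If $|\varkappa(X,X')|\le C(1+\rho+\rho')^2(1+|l|)$, then \eqref{loc1} implies
\begin{equation}\label{replace}
  \iint_{U\times U}\varkappa=\iint\varkappa\,G(X)G(X')\dd X\dd X'+O(\sd+\epsilon).
\end{equation}
To see this, replace $\eta$ by $G$ in one variable at a time, and bound
$|\varkappa|$ by $C(1+\rho)^3+C(1+\rho')^3+C(1+\min(\rho,\rho'))^2l_-$. In
particular $\epsilon\varkappa$ contributes $O(\cE)$ if its Gaussian average
vanishes, and $\epsilon^2\varkappa$ always contributes $O(\cE)$. For instance,
inserting $r=R+\epsilon X_1$ in $\int(r^2-1)\dd\mu=0$ gives
\begin{equation}\label{Rbound}
  |R-1|\le C\int_{U^c}|r^2-1|\dd\mu+C\cE\le C\beta^{-1/2}W+C\cE.
\end{equation}

\begin{lem}\label{energy}
$\displaystyle\cD\ge L(\eta\1_U)-L(G)+\frac54\int_{U^c}w\dd\mu+\frac W{30}-C\cE$.
\end{lem}

\begin{proof}
We have $\log\frac1\delta=\beta-l+\frac12\log(rr')$. For $\rho,\rho'\le2\beta$,
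formula \eqref{Fexp} therefore gives
\begin{equation}\label{Cexp}
\begin{split}
  \cC={}&l+\frac\epsilon2(X_1+X_1')(l-1-c_0)
  +\frac{3\beta\epsilon^2}{16}\bigl((X_1-X_1')^2-(X_2-X_2')^2\bigr)\\
  &+\frac\beta2(r-1)(r'-1)
  +O\Bigl(\bigl(|R-1|+\epsilon^2(1+\rho+\rho')^2\bigr)(1+|l|)\Bigr).
\end{split}
\end{equation}
The second and third terms have zero Gaussian average. The fourth has a
nonnegative integral over $U\times U$, and $\iint_{U\times U}|l|\le C$. We
conclude with \eqref{replace}, \eqref{Rbound} and \eqref{loc2}.
\end{proof}

\subsection{A comparison principle}

We next show that the truncation at the level $\Lambda$ removes little mass. We
use parabolic symmetrization \cite{ALT}, which was applied to planar vorticity in
\cite{GGL}. Let $f^*$ be the decreasing rearrangement of $f$ with respect to
$\dd\sigma$, let $k(s,\tau)=\int_0^sf^*$, and let
$\cL=\Delta+\frac12X\cdot\nabla+1$.

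\begin{lem}\label{compare}
Let $h\ge0$ be a radial nonincreasing solution of $\tau\partial_\tau h=\cL h$ on
$[\tau_0,\tau_1]$, with $h\le h_1$ and $k_h(s_1)>1$ for some constants $h_1,s_1$.
If $k\le k_h$ at time $\tau_0$, then $k\le k_h+C\beta^{-1/4}$ on $[\tau_0,\tau_1]$,
where $C$ also depends on $h_1,s_1$. In particular
\begin{equation}\label{dense}
  \mu(\{f>\Lambda\})\le C\beta^{-1/4}.
\end{equation}
\end{lem}

\begin{proof}
By analyticity the critical set of $f$ is negligible. Hence $k$ is $C^1$, $f^*$ is
locally absolutely continuous, and $f^*(s)$ is a regular value for almost every
$s$. Let $D=\{f>f^*(s)\}$ and $P=(4\pi\epsilon)^{-1}\int_{\partial D}r\dd\ell$,
where $\dd\ell$ is arc length in the variable $x$. We integrate the equation for
$\omega/r$ over $D$. The transport term vanishes and the term $\frac2r\partial_r$
is nonpositive. The coarea formula and the Cauchy--Schwarz inequality give
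\[
  \tau\partial_\tau k\le s\,\partial_sk+P^2\partial_s^2k.
\]
Let $\phi(r)=\min(1,(2r-1)_+)$, so that $\phi^2\le\phi\le r$ and $|\phi'|\le4r$.
The sharp planar Sobolev inequality for the $BV$ function $\phi\1_D$ reads
$\sqrt{s'}\le P+4\epsilon s$, where $s'=\int_D\phi^2r^{-1}\dd\sigma\le s$. For
$s\le s_1$ this yields $s-P^2\le C\int_D(|r-1|+\epsilon)\dd\sigma$. Integrating
over the levels of $f$ and using \eqref{loc1},
\[
  \int_0^{s_1}(s-P^2)_+|\partial_s^2k|\dd s\le C\int(|r-1|+\epsilon)\dd\mu\le C\beta^{-1/2}.
\]
Since $\tau\partial_\tau k_h=s(\partial_s+\partial_s^2)k_h$, the difference
$y=k-k_h$ satisfies
\[
  \tau\partial_\tau y\le s(\partial_s+\partial_s^2)y+(s-P^2)_+|\partial_s^2k|.
\]
The set $\{y>0\}$ lies in $(0,s_1)$. On each of its components
$\int s\,\partial_sy=-\int y$ and $\int s\,\partial_s^2y\le0$. Thus
$Y=\int y_+\dd s$ satisfies $\tau\partial_\tau Y\le-Y+C\beta^{-1/2}$ and
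$Y(\tau_0)=0$, whence $Y\le C\beta^{-1/2}$. As $\partial_sy\ge-h_1$, we get
$y\le C\sqrt Y$.

The choice $h=1.02\,G$, $s_1=4$ is admissible: $k_h=1.02(1-e^{-s})$ is concave,
$k_h(4)>1$, and $k\le\min(1,s/4)$ initially. It gives
$\int(f-1.02)_+\dd\sigma=\sup_s(k-1.02s)\le C\beta^{-1/4}$, and \eqref{dense}
follows.
\end{proof}

\section{Energy estimates and stability proof}\label{sec4}

\subsection{Coercivity of the functional}

We begin with two bounds on $N_p=1+\int\psi_p(f)\dd\sigma-\mu(\{\dagger\})$. The
function $\psi_p$ is convex, with $\psi_p(0)=0$, $\psi_p'\le Cq$ and
$y\psi_p'-\psi_p=q\bar y^p$. If $y<G$, convexity gives
$\psi_p(y)-\psi_p(G)\le(G-y)(1-G^q)\le q\rho^2(G-y)$. Also
$r\psi_p(\eta/r)=\psi_p(\eta)+O(q|r-1|\eta)$ for $\rho\le2\beta$. Hence, if
$\1_U\le\phi\le\1_{\{\rho\le2\beta\}}$,
\begin{equation}\label{Xi}
\begin{split}
  \int\phi\,\psi_p(f)\dd\sigma-\Bigl(\frac1p-1\Bigr)
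  &\le Cq\Bigl(\epsilon+\int_{\rho<2\beta}\bigl((\eta-G)_++\rho^2(G-\eta)_+
  +|r-1|\eta\bigr)\dd X\Bigr)\\
  &\le Cq\,(\sd+|R-1|+\epsilon).
\end{split}
\end{equation}
Next, let $m_q=\int_{U^c}(1-f^q)_+\dd\mu\le m$. Then
\begin{equation}\label{mq}
  N_p\ge1+\int_U\psi_p(f)\dd\sigma-m_q,\qquad
  \int_\epsilon^1m_q\frac{\dd q}q\le\frac54\int_{U^c}w\dd\mu+C\epsilon^2.
\end{equation}
To check the second bound, note that $\int_\epsilon^1(1-f^q)_+\dd q/q$ is always
at most $\beta$, which equals $w$ at $\dagger$. It is at most $w+3$ where
$f\ge e^{-3\rho}$. The remaining part of $U^c$ has measure at most
$C\beta\epsilon^3$.

\begin{prop}\label{coercive}
We have $\cF\ge-o(1)$. There is $C_*$ such that $\cH=\cG+C_*\epsilon^2$ satisfies
\begin{equation}\label{coer}
  \|\eta-G\|_1^2+W+|\cD|+\epsilon^2\le C\cH,\qquad\cH\le C,\qquad
  \cE\le C\cR,\quad\hbox{where }\cR=\epsilon\sqrt{\cH}+\beta^{-2}\cH.
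\end{equation}
\end{prop}

\begin{proof}
{\em Step 1: a global lower bound.} Let $h$ be the multiple of $r\bar f\1_U$ with
$\|h\|_1=1$. The normalizing factor is $1+o(1)$ by \eqref{outer} and
\eqref{dense}. From \eqref{loc1} and \eqref{dense} we get $\|h\|_*\le C$ and
$L(\eta\1_U)\ge L(h)-o(1)$. Comparison with the density $c(2+\rho)^{-3}$ shows
that $\int h\log h\dd X\ge-C$, hence $\|h\|_p^p=1+O(q)$. Since
$\psi_p(f)\ge\bar f^p-\bar f$, it follows from \eqref{mq} that
$N_p\ge\|h\|_p^p-m_q-o(q)$. By convexity
\begin{equation}\label{Alow}
  A_p\ge\sA_p(\|h\|_p^p)-(1+Cq)m_q-o(q).
\end{equation}
Lemma~\ref{energy} and \eqref{mq} now give
\begin{equation}\label{global}
  \cF\ge\cF_0(h)+W/30-o(1),
\end{equation}
and Lemma~\ref{positive} proves the first assertion. As $A_p\le Cq$, we also
deduce from \eqref{Alow} that $\cA\le C$.

\smallskip\noindent
{\em Step 2: expansion at the Gaussian.} Let $v=\eta\1_U-G$ and
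\[
  B=\int b\dd X,\qquad b=\Phi(G+v)-\Phi(G)-\Phi'(G)v\ge0.
\]
We have $\Phi(y)\le Cy$, and $\Phi'(y)=-\log\log(1/y)+O(1)$ for $y\le\frac12$. So
$B\le C$ by \eqref{loc1}. We use $A_p\ge N_p-1/p$ and \eqref{mq}, and we extend
the integral of the core part to $1<p<p_0$ by \eqref{Xi}. This gives
\[
  \int_{p_0}^2\frac{A_p}{pq}\dd p\ge\int_Ur\Phi(\eta/r)\dd X-\int\Phi(G)\dd X
  -\frac54\int_{U^c}w\dd\mu-C(\cE+|R-1|).
\]
In $U$ we have
$r\Phi(\eta/r)=\Phi(\eta)-\epsilon X_1\Upsilon(\eta)+O((|R-1|+\epsilon^2\rho^2)\eta)$,
where $\Upsilon(y)=\int_1^2\bar y^p\dd p/p$ is Lipschitz. The middle term
contributes $O(\cE)$, because $X_1\Upsilon(G)$ is odd. We add Lemma~\ref{energy}
and use the first assertion of Lemma~\ref{arnold}. As $\int v\dd X=-m=o(W)$, and
in view of \eqref{Rbound}, we arrive at
\begin{equation}\label{expand}
  \cF\ge B+L(v)+W/40-C\cE.
\end{equation}

\smallskip\noindent
{\em Step 3: what $B$ controls.} Fix $\varsigma=\min(c_1,\frac1{20})$, and let
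$v_1=v\1_{\{|v|\le\varsigma G\}}$ and $v_2=v-v_1$. For some large $\rho_1$,
\begin{equation}\label{breg}
  b\ge\frac{\Phi''(G)v_1^2}{2(1+\varsigma)}+\frac{c|v_2|}{1+\rho^2},\qquad
  b\ge c\min(|v|,v^2),\qquad
  b\ge c|v|\log\rho\ \hbox{ if }\rho\ge\rho_1,\ G+v\ge\rho^{-8}.
\end{equation}
The first bound follows from $\Phi''(y)\ge\Phi''(G)/(1+\varsigma)$ for
$y<(1+\varsigma)G$ and from convexity. The second holds because
$\Phi''\ge1/\Lambda$ on $(0,\Lambda)$. The third follows from
$b\ge\frac y2(\Phi'(y/2)-\Phi'(G))$ with $y=G+v$. We apply the first bound, with
the Cauchy--Schwarz inequality on the set $\{|v|\le G\}$, and find
\begin{equation}\label{dB}
  \|\eta-G\|_1\le2\|v_-\|_1\le C\sqrt B,\qquad\sd\le C\sqrt B+C\beta^5(B+m).
\end{equation}
Similarly $\|v_1\|_*\le C\sqrt B$. For any $\lambda\ge\rho_1$,
\begin{equation}\label{v2}
  \|v_2\|_*\le C_\lambda\sqrt{B\|v\|_1}+CB+C\sqrt B/\lambda.
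\end{equation}
The first term accounts for $\rho<\lambda$, and the second for $\rho\ge\lambda$,
$G+v\ge\rho^{-8}$. On the remaining set $|v_2|\le\rho^{-8}$, and the third term
comes from the Cauchy--Schwarz inequality. Finally
\begin{equation}\label{vpot}
  \sup_X\int l_-\,|v(X')|\dd X'\le C(\sqrt B+S).
\end{equation}
Indeed the part of $v$ where $G+v\le3$ is $O(\sqrt B)$ in $L^2$. The other part
has mass $m'\le\min(1,CB)$, and we use \eqref{young} with $\gamma=1/m'$.

\smallskip\noindent
{\em Step 4: compactness.} Let $Z=B+W+\cA+S\le C$. We claim that
$\cG\ge cZ-C\epsilon^2$. In view of \eqref{dB} and $|\cD|\le|\cG|+2\cA+S$, this
implies \eqref{coer}. As in \cite{BE} we argue by contradiction. If the claim
fails, there is a sequence of solutions and times satisfying \eqref{boot}, indexed
by $j$, with $\epsilon\to0$ and $\cG<Z/j-j\epsilon^2$. By \eqref{global},
the quantities $\cF_0(h)$, $W$, $\cA$ and $S$ tend to zero. Since
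$N_p-\|h\|_p^p=o(1)$, along a subsequence $\|h\|_p^p\to1/p$ for almost every
$p\in(1,2)$. Dominated convergence in $\cF_0(h)$ gives $L(h)\to L(G)$. The
monotone functions $h^*\le\min(C,1/s)$ converge along a further subsequence. The
limit has the same $L^p$ norms as $e^{-s}$ for $1<p<2$, and so equals $e^{-s}$ by
uniqueness of the Mellin transform. Lemma~\ref{compact} and \eqref{center} now
show that $\|v\|_1\to0$.

By \eqref{loc1} we have $|L(v)|\le C\|v\|_1\to0$, so $B\to0$ by \eqref{expand}.
Then \eqref{v2} gives $\|v_2\|_*=o(\sqrt B)$ along the sequence, and \eqref{vpot}
gives $L(v)=L(v_1)+o(B+S)$. By \eqref{center}, the two moments of $v_1$ in
Lemma~\ref{arnold} are $o(\sqrt B)+O(m+\epsilon)$. That lemma and \eqref{breg}
yield
\[
  B+L(v)\ge B-(\tfrac12-c_1)\|v_1\|_\Phi^2-o(Z)-C\epsilon^2\ge c_1B-o(Z)-C\epsilon^2.
\]
As $\cE\le C\epsilon\sqrt B+o(Z)+\epsilon^2$, inequality \eqref{expand} gives
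$\cG\ge cZ-C\epsilon^2$ along the sequence, a contradiction.
\end{proof}

\subsection{Time evolution of the functional}\label{ssec42}

Take smooth radial functions $\chi,\tilde\chi\ge0$ of $X/\beta$ with
$\chi^2+\tilde\chi^2=1$, such that $\chi=1$ in $U$ and $\chi=0$ for
$\rho\ge2\beta$. We define
\begin{gather*}
  v_p=\sqrt r\,\chi\bar f^{p/2},\qquad n=1-\int\chi^2\bar f\dd\sigma,\qquad
  i=\int\tilde\chi^2r^2\dd\mu,\qquad
  I=\int\Bigl(\tilde\chi^2|\nabla\bar f|^2+\frac{|\nabla g|^2}{f}\Bigr)\dd\sigma,\\
  \cQ=\int_{5/4}^{7/4}Q_p(v_p)\dd p+|A_2|+I,\qquad\cN=\cQ+n+i.
\end{gather*}
Thus $n=\int\tilde\chi^2\dd\mu+\xi$ with $\xi=\int\chi^2g\dd\sigma$, and
$n+i=o(1)$. The conservation of impulse gives
$(R^2-1)\int\chi^2\dd\mu=n-\xi-i+O(\cE)$, hence
\begin{equation}\label{impulse}
  R-1\le\tfrac12(n-i)+o(n+i)+C\cE,\qquad|R-1|\le n+i+C\cE.
\end{equation}

\begin{prop}\label{dissip}
If $\alpha$ is a small enough absolute constant, then for almost every $\tau$
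\begin{equation}\label{diss}
  \tau\partial_\tau\cG\le-c\,\cN+C\cR,\qquad
  \|\eta-G\|_1\le C(\sqrt{\cN}+\epsilon\beta^3).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{coer} and \eqref{Rbound}, the quantities $\cE$, $\epsilon|R-1|$ and
$\beta^{-2}m$ are all $O(\cR)$.

\smallskip\noindent
{\em Step 1: the enstrophy outside the bounded core.} For a function $\phi$
vanishing at infinity, $r^{3/2}|\phi|$ is bounded both by
$\int r^{3/2}|\partial_r\phi|\dd r$ and by $\int r^{3/2}|\partial_z\phi|\dd z$.
Multiplying and integrating,
\[
  \int r^2\phi^2\dd\sigma\le4\pi\Bigl(\int\sqrt r\,|\nabla\phi|\dd\sigma\Bigr)^2.
\]
We apply this to $\phi=g$ and to $\phi=\tilde\chi(f-\gamma)_+$, where
$\gamma=(\log\beta)^{-1/2}$. By \eqref{dense} and \eqref{outer} we have
$\int_{f>\Lambda}r\dd\mu=o(1)$ and $\int_{U^c}r\dd\mu\le C\gamma^2$. The
Cauchy--Schwarz inequality and the bound $f^2\le4(f-\gamma)_+^2+2\gamma f$ then give
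\begin{equation}\label{GN}
  \int r^2g^2\dd\sigma=o(I),\qquad
  \int\tilde\chi^2r^2f^2\dd\sigma\le C\gamma\,(i+I+\cR).
\end{equation}
We also have $-\chi^2\log\chi^2\le\tilde\chi^2$, and
$\int_1^2\bar f^p\dd p\le2f/|\log\gamma|+Cf^2/\sqrt\gamma$, as one sees by
distinguishing whether $f\le\sqrt\gamma$. Therefore
\begin{equation}\label{transition}
  -\int_1^2\!\!\int v_p^2\log\chi^2\dd X\dd p=o(\cN+\cR).
\end{equation}

\smallskip\noindent
{\em Step 2: the differential inequality.} We split $N_p=C_p+T_p$, where
\[
  C_p=\|v_p\|_2^2,\qquad T_p=O_p+p\Lambda^q\int g\dd\sigma,\qquad
  O_p=\int\tilde\chi^2\bar f^p\dd\sigma.
\]
By \eqref{loc1} and \eqref{dense}, $c\le C_p\le N_p\le C$. Since
$O_1+\int g\dd\sigma\le n$ and $\int_1^2\bar f^p|\log\bar f|\dd p\le\bar f$,
\begin{equation}\label{Tp}
  T_p\le3n,\qquad\int_{p_0}^2|T_p'|\dd p\le3n,\qquad T_{p_0}\le(1+C\epsilon)n,\qquad
  O_p\le\Lambda T_{p_0}\quad(p\ge p_0).
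\end{equation}
The bound $|v_p^2-\chi^2G^p|\le C|\eta-G|+C|r-1|G$ and the symmetry of $\chi^2G^p$
imply
\begin{equation}\label{freeze}
  \int v_p^2\log r\dd X=C_p\log R+O(\cR),\qquad\int r^2v_2^2\dd X=R^2C_2+O(\cR).
\end{equation}
By \eqref{laws}, \eqref{GN} and \eqref{freeze},
\begin{equation}\label{Ddot}
  \tau\partial_\tau\cD=\int r^2f^2\dd\sigma-\frac12
  \le A_2+(R^2-1)C_2-T_2+C\xi+o(\cN)+C\cR.
\end{equation}
Let $J_p$ and $\tilde J_p$ be the integrals of $\bar f^{p-2}|\nabla\bar f|^2$
against $\chi^2\dd\sigma$ and $\tilde\chi^2\dd\sigma$. Again by \eqref{laws},
\[
  \frac{\tau\partial_\tau N_p}{pq}\le\frac{C_p+O_p}{p}-J_p-\tilde J_p,\qquad
  \tau\partial_\tau S\le n-\int\frac{|\nabla g|^2}{f}\dd\sigma.
\]
With $\Xi=\sqrt r\chi$, integration by parts gives
$\|\nabla v_p\|_2^2=\frac{p^2}4J_p-\int\bar f^p\,\Xi\Delta\Xi\dd X$. The last
integral is $O(\epsilon^2+\beta^{-2}m)$. Moreover
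$\int v_p^2\log v_p^2=pC_p'+\int v_p^2\log(r\chi^2)$. The definition of $Q_p$ thus
becomes
\[
  \frac{C_p}p-J_p=-C_p'-\vartheta_p(C_p)-\frac1p\Bigl(Q_p(v_p)+C_p\log R
  +\int v_p^2\log\chi^2\dd X\Bigr)+O(\cR).
\]
Let $H_p=A_p+\alpha|A_p|$ and
$\lambda_p=(1+\alpha\,\mathrm{sgn}A_p)(pN_p)^{2/p-1}\in[c,C]$. Almost everywhere we
have $\partial_\tau H_p=\lambda_p\partial_\tau N_p$ and, by \eqref{Aprime},
\[
  -\lambda_p\bigl(C_p'+\vartheta_p(C_p)\bigr)
  =-H_p'+\lambda_p\bigl(T_p'+\vartheta_p(N_p)-\vartheta_p(C_p)\bigr).
\]
We integrate over $p_0<p<2$. The boundary term $-H_2=-A_2-\alpha|A_2|$ cancels the
first term in \eqref{Ddot}. The motion of the endpoint $p_0$ contributes
$-H_{p_0}/(2p_0)$. Using \eqref{transition}, we obtain
\begin{equation}\label{Gdot}
  \tau\partial_\tau\cG\le-c\,\cQ+\cT+C\xi+o(\cN)+C\cR,
\end{equation}
where
\begin{align*}
  \cT={}&(R^2-1)C_2-T_2+\alpha n+\Bigl(1-\frac1{2p_0}\Bigr)H_{p_0}\\
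  &+\int_{p_0}^2\lambda_p\Bigl(T_p'+\frac{O_p}p+\vartheta_p(N_p)-\vartheta_p(C_p)
  -\frac{C_p}p\log R\Bigr)\dd p.
\end{align*}
By \eqref{Tp} and $A_{p_0}\le C\epsilon$ we have $\cT+C\xi\le o(1)$. So both
inequalities in \eqref{diss} hold whenever $\cQ$ exceeds a given constant
$\cQ_0(M)>0$. From now on we assume that $\cQ\le\cQ_0$, with $\cQ_0$ small.

\smallskip\noindent
{\em Step 3: the core is nearly Gaussian.} By Lemma~\ref{LSI} there are
$p\in(\frac54,\frac74)$, $\gamma_1$ and $b$ such that
$\|v_p-\gamma_1G_b^{p/2}\|_2\le C\sqrt{\cQ}$. Since $c\le C_p\le C$, we have
$c\le\gamma_1\le C$. As $v_p$ is bounded and $4/p>2$,
\[
  \tfrac12\gamma_1^{4/p}+O(\sqrt{\cQ})=\int v_p^{4/p}\dd X
  =C_2+O(n+|R-1|+\epsilon\beta),
\]
and $C_2=\frac12+A_2-T_2$. By \eqref{impulse},
$|\gamma_1-1|\le C(\sqrt{\cN}+\epsilon\beta^3)$. Now
$v_p^{2/p}\le(1+C|r-1|)\eta$ and
$(G_b-v_p^{2/p})_+\le2G_b^{1/8}|G_b^{p/2}-v_p|$. Hence
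\[
  \|\eta-G_b\|_1\le2\|(G_b-\eta)_+\|_1\le C(\sqrt{\cN}+\epsilon\beta^3),
\]
and \eqref{center} gives the second inequality in \eqref{diss}.

We may assume that $\gamma_1\le1.01$. On the set $\{f>\Lambda,\ \chi^2\ge0.99\}$
we have $v_p^2\ge1.04$, so its $\sigma$-measure is at most $C\cQ$. The rest of
$\{f>\Lambda\}$ has $\sigma$-measure at most $100n$. By \eqref{GN} and the
Cauchy--Schwarz inequality, $\xi=o(\cN)$.

\smallskip\noindent
{\em Step 4: the sign of $\cT$.} By Step~3 we can choose $\cQ_0$ and $\epsilon_*$
so that $|pC_p-1|\le\alpha$ and $|pN_p-1|\le\alpha$ for all $p\in[1,2]$. Then
$|\lambda_p-1|\le3\alpha$ and $|\vartheta_p(N_p)-\vartheta_p(C_p)|\le2\alpha T_p$.
Estimate \eqref{Xi} with $\phi=\chi^2$ gives $N_{p_0}-1/p_0\le T_{p_0}-n+C\cR$,
and therefore
\[
  H_{p_0}\le T_{p_0}-n+2\alpha n+C\cR.
\]
Up to a relative error $O(\alpha)$, the two terms of $\cT$ that contain $R$ add up
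to $(R-1)(1-\int_1^2p^{-2}\dd p)=\frac12(R-1)$. Also $\int T_p'\dd p=T_2-T_{p_0}$.
By \eqref{Tp} and \eqref{impulse} there is an {\em absolute} constant $C_0$ such
that
\begin{align*}
  \cT&\le\tfrac12(R-1)+\tfrac12(T_{p_0}-n)-T_{p_0}+\Lambda\log2\;T_{p_0}
  +C_0\alpha(n+i)+C\cR\\
  &\le-\bigl(\tfrac34-\Lambda\log2\bigr)n-\tfrac14i+(C_0\alpha+o(1))(n+i)+C\cR.
\end{align*}
We fix $\alpha$ so that $C_0\alpha\le\frac1{100}$. Then \eqref{Gdot} gives the
first inequality in \eqref{diss}.
\end{proof}

The dissipation controls the functional with the loss of a factor $\beta$.

\begin{lem}\label{upper}
$\cG\le C\beta\cN+C\beta^{-1/3}$.
\end{lem}

\begin{proof}
Since $\cG\le C$ we may assume that $\cN\le1/\beta$. Then $|R-1|\le C/\beta$ by
\eqref{impulse}, and $\|\eta-G\|_1+m\le C\beta^{-1/2}$ by \eqref{diss}. By
\eqref{fsup}, $S\le\int g\log_+f\dd\sigma\le C\beta n$. As $\cC\le\beta\Pi+c_0$,
the pairs with $\max(\rho,\rho')\ge2\beta$ contribute at most $C\beta(n+i)$ to
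\eqref{cost}. By \eqref{Cexp} and \eqref{loc1}, the other pairs contribute at most
$L(G)+C\beta^{-1/2}\log\beta$. Finally
$\int_{U^c}\psi_p(f)\dd\sigma\le Cqm$, and the first line of \eqref{Xi} gives
$(A_p)_+\le Cq\beta^{-1/2}\log\beta$.
\end{proof}

\subsection{The speed of the ring}

Fix $\Theta\in C_c^\infty(\Omega)$ such that $\Theta=\sqrt r\,z$ in the disk of
radius $\frac18$ centered at $(1,0)$. For $|a-\bar z|\le\frac1{20}$, the function
$a\mapsto\int\Theta(r,z-a)\dd\mu$ has derivative $-1+o(1)$. Its value at $\bar z$
is $O(m+\cE)$. So it has a unique zero $a(t)$ in that interval, and
\begin{equation}\label{az}
  |a-\bar z|\le C(m+\cE)=o(1).
\end{equation}
By \eqref{loc1} and the continuity of $\omega$ in $L^1$, the centers $\bar x$ at
nearby times are $O(\epsilon)$ apart. The implicit function theorem then shows
that $a$ is continuous, and $C^1$ for $t>0$.

\begin{prop}\label{speed}
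Let $\cW=W+\cE+\beta\epsilon^2$. Then $4\pi\dot a=E+\frac32+O((1+\nu)\cW)$.
\end{prop}

\begin{proof}
We write $\Theta$ for $\Theta(r,z-a)$, and we set
$Y=r^{-1}(\partial_z\Theta,-\partial_r\Theta)$ and $j=r^{-2}\partial_z\Theta$. We
differentiate the relation $\int\Theta\dd\mu=0$ using \eqref{NS}. The transport
term is $\int Y\cdot\nabla_x\Psi\dd\mu$, and we symmetrize it in $x,x'$. This gives
\begin{equation}\label{virial}
  4\pi\dot a\int\partial_z\Theta\dd\mu=\iint j\,\cK+\iint\cK_1
  +4\pi\nu\int\Bigl(\Delta_x\Theta-\frac{\partial_r\Theta}{r}\Bigr)\dd\mu,
\end{equation}
where
\[
  \cK_1=\sqrt{rr'}\,\delta^2F'(\delta^2)
  \Bigl(2\,\frac{(x-x')\cdot(Y(x)-Y(x'))}{|x-x'|^2}-j(x)-j(x')\Bigr).
\]
In $U$ the viscous integrand equals $-\frac34r^{-3/2}(z-a)$, so the last term in
\eqref{virial} is $O(\nu\cW)$ by \eqref{az}.

By \eqref{Rbound} and the definition of $W$,
\[
  \int(r-1)^2\dd\mu+\mu\bigl(\{|x-(1,a)|>\tfrac18\}\bigr)\le C\cW/\beta.
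\]
Suppose that $|\phi|\le C(1+r^2)$, and that in the disk $|x-(1,a)|\le\frac18$ the
function $\phi$ is smooth, depends only on $r$, and vanishes at $r=1$. Subtracting
a multiple of $r^2-1$, which has zero mean, we get $\int\phi\dd\mu=O(\cW/\beta)$.
This applies to $\partial_z\Theta-1$, to $j-1$ and to $(j-1)r^2$. In particular
$\int\partial_z\Theta\dd\mu=1+O(\cW/\beta)$, and by \eqref{cost}
\[
  \iint j\,\cK=E-\iint(j-1)\,\cC+O(\cW).
\]
The pairs outside $U\times U$ contribute $O(W)$ to the last integral, by
\eqref{loc2}. In $U$ we have $j-1=-\frac32\epsilon X_1+O(|R-1|+\epsilon^2\rho^2)$.
By \eqref{Cexp} and \eqref{replace}, the pairs in $U\times U$ contribute
$O(|R-1|+\cE)$.

Finally $|\cK_1|\le C\sqrt{rr'}$, so $(U\times U)^c$ contributes $O(W)$ to
$\iint\cK_1$. Near $(1,a)$ we have $Y=(r^{-1/2},-\frac12r^{-3/2}(z-a))$. The
Jacobian matrix of $Y$ at that point is $-\frac12\mathrm{Id}$, which is the reason
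for the weight $\sqrt r$ in $\Theta$. By \eqref{Fexp}, on $U\times U$,
\[
  \cK_1=\tfrac32+\epsilon\varkappa(X,X')
  +O\bigl(|R-1|+|a-\bar z|+\epsilon^2(1+\rho+\rho')^2(\beta+|l|)\bigr),
\]
where $\varkappa$ is odd and $|\varkappa|\le C(\rho+\rho')$. Hence
$\iint\cK_1=\frac32+O(\cW)$. Since $E=O(\beta)$, the result follows from
\eqref{virial}.
\end{proof}

\subsection{Conclusion of the proofs}\label{ssec44}

\begin{proof}[Proof of Theorem~\ref{main1}]
As long as \eqref{boot} holds, Propositions~\ref{coercive} and \ref{dissip} give
\begin{equation}\label{ODE}
  \tau\partial_\tau\cH\le-c\,\cN+C\epsilon\sqrt{\cH}+C\beta^{-2}\cH.
\end{equation}
The integrals of $\epsilon$ and $\beta^{-2}$ against $\dd\tau/\tau$, up to time
$\tau$, are at most $2\epsilon$ and $2/\beta$. Hence
\begin{equation}\label{stable}
  \sqrt{\cH(\tau)}\le e^{C/\beta}\bigl(\sqrt{\cH(\tau')}+C\epsilon\bigr),\qquad
  \tau_0\le\tau'\le\tau.
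\end{equation}
For small $\epsilon_*$ it follows that $\cG\le M+1$. Since $\cF\ge-o(1)$, we get
$\alpha(\cA+S)\le M+2$ and $\cD\le\cG+\cA\le2(M+2)/\alpha$. These bounds improve
\eqref{boot}, which therefore holds until $\epsilon=\epsilon_*$.

Integrating \eqref{ODE} gives $\int\cN\dd\tau/\tau\le C$. With \eqref{diss} this
proves \eqref{m4}. Next we have $\tau\partial_\tau=-\frac12\partial_\beta$ and
$\cH\le C$. By \eqref{ODE} and Lemma~\ref{upper} there is
$\kappa\in(0,\frac1{12}]$ such that
\[
  \partial_\beta\cH\ge\frac{4\kappa}{\beta}\,\cH-C\beta^{-4/3},\qquad\hbox{hence}\qquad
  \cH\le C\theta^{4\kappa}+C\beta^{-1/3},\qquad\theta=\frac\beta{\beta_0}.
\]
If $\beta\ge\sqrt{\beta_0}$, then $1/\beta\le\theta$ and $\cH\le C\theta^{4\kappa}$.
If $\beta<\sqrt{\beta_0}$, we apply \eqref{stable} from the time at which
$\beta=\sqrt{\beta_0}$, and get $\cH\le C(\beta_0^{-2\kappa}+\epsilon^2)$. In both
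cases
\[
  \cH\le C(\theta^{2\kappa}+\epsilon^2).
\]
Now \eqref{m1} follows from \eqref{coer}. As $W+\cE\le C\cH$, estimate \eqref{m2}
follows from \eqref{Rbound} and \eqref{az}, and \eqref{m3} from
Proposition~\ref{speed} and \eqref{Ddef}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
For small $d$ the data satisfy \eqref{class} with $M=M(\varpi)$, so all the
estimates above apply. The function $h=4\pi\tau\varpi_t(\epsilon X)$ solves
$\tau\partial_\tau h=\cL h$ and depends on time only through $\tau/\tau_0$. As
$\tau/\tau_0\to\infty$ it converges to $G$ uniformly, with a Gaussian upper bound.
The speed in the statement is $(4\pi)^{-1}(\beta+c_0+\frac32-L(h))$.

Fix $\lambda>1$ and let $d\to0$. On $[\tau_0,\lambda\tau_0]$ the function $f$ is
bounded, by \eqref{fsup}. Lemma~\ref{compare} applies to $(1+\varsigma)h$ for
every $\varsigma>0$, and gives $k\le k_h+o(1)$. We write
$(f^*)^2-(h^*)^2=(f^*+h^*)\partial_s(k-k_h)$, integrate by parts and use
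\eqref{loc1}. This gives $\int r^2f^2\dd\sigma\le\|h\|_2^2+o(1)$. Now
$\tau\partial_\tau L(h)=\|h\|_2^2-\frac12$, and $\cD=L(h)-L(G)+o(1)$ initially by
\eqref{Fexp}. So $\cD\le L(h)-L(G)+o(1)$ on the whole interval, and by
Lemma~\ref{energy}
\[
  L(\eta\1_U)+W/30\le\cD+L(G)+o(1)\le L(h)+o(1).
\]
We apply Lemma~\ref{compact} along any sequence for which $\tau/\tau_0$ converges.
The limit is not translated, because $G*h$ has its only maximum at the origin.
Hence $\|\eta-h\|_1$, $W$ and $\cD+L(G)-L(h)$ tend to zero, uniformly on the
interval. With Proposition~\ref{speed} this proves the theorem for
$\tau\le\lambda\tau_0$.

At time $\lambda\tau_0$, these limits and the first line of \eqref{Xi} show that
$\limsup_{d\to0}\cH$ is bounded by a quantity that vanishes as
$\lambda\to\infty$. By \eqref{stable}, $\cH$ stays as small as we wish at later
times, provided $\lambda$ is large and $\epsilon\ge d$ is small. At those times
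$\|h-G\|_1$ and $L(h)-L(G)$ are small as well. We conclude with \eqref{coer} and
Proposition~\ref{speed}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $\omega^1_0$ be as in Theorem~\ref{main2}, with a fixed $\varpi$ and
$\Gamma=r_0=1$. Let $\omega^2_0$ be the uniform probability density on
$[\frac12,r_2]\times[-\ell,\ell]$, where $r_2$ is chosen so that
$\int r^2\omega_0^2\dd x=1$. We set
$\omega_0=(1-\beta_0^{-1})\omega_0^1+\beta_0^{-1}\omega_0^2$. Since $\cK\ge0$, its
energy is at least $(1-\beta_0^{-1})^2(\beta_0-C)$. So \eqref{class} holds with a
fixed $M$ when $\ell$ is large.

Fix $d$ and $\nu=d^3$, and let $\ell\to\infty$. The energy and the enstrophy of
$\omega^2_0$ are $O(1/\ell)$. Strong solutions depend continuously on their data
in $H^1(\R^3)$. Hence $\omega$ converges in $L^2(\R^3)$, uniformly on bounded time
intervals, to the solution $\tilde\omega$ with data $(1-\beta_0^{-1})\omega_0^1$.
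For large $\ell$ the cores of $\omega$ and $\tilde\omega$ therefore overlap, and
$\mu(U)\le1-\frac34\beta_0^{-1}$. This gives the second assertion. By
Theorem~\ref{main2}, on the interval considered the core of $\tilde\omega$ has
mean speed $(1-\beta_0^{-1})\langle V\rangle+o(1)$ as $d\to0$, where
$\langle V\rangle$ is the mean of $V$. The length of the interval tends to
infinity and $V/\beta_0\to\lambda/(4\pi)$, so the first assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{filament}]
Mollifications of the filament are rings of thickness $d\to0$ and fixed defect.
At fixed $\nu$, a subsequence of the corresponding solutions converges for $t>0$
to the filament solution. This is its construction in \cite{FS}, and uniqueness is
proved in \cite{GS2}. We have $\theta(t)\to0$ for each $t>0$, and $a(0)\to0$ by
\eqref{az}. By \eqref{m3} the functions $a$ converge along a further subsequence,
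and \eqref{m1}--\eqref{m3} pass to the limit with $\theta=0$. Moving the center of
the Gaussian by $O(\epsilon^2)$ costs $O(\epsilon)$ in $L^1$. The explicit formula
for $\omega_\lin$ in \cite{GS1} shows that it is $O(\epsilon)$-close in $L^1$ to
$\mathsf g_\tau(\cdot-(1,0))$. This proves the two estimates.

Replacing $a$ by $\int_0^tV$ costs $O(\epsilon\beta t)$ in $L^1$. If
$t\le\Rey^\sigma$, then $t\le\epsilon^{-2\sigma/(1-\sigma)}$ because
$\epsilon^2=t/\Rey$. Finally $2\sigma/(1-\sigma)<3\sigma$ for $\sigma<\frac13$.
\end{proof}

\appendix
\section{Appendix to Section~\ref{sec2}}\label{secA}

\begin{proof}[Proof of Lemma~\ref{positive}]
Let $h$ evolve by $\partial_th=\cL h$, and write $N_p=\|h\|_p^p$ and
$A_p=\sA_p(N_p)$. Integration by parts gives $\partial_tL(h)=N_2-\frac12=A_2$.
By Lemma~\ref{LSI},
\[
  \frac{\partial_tN_p}{pq}=\frac{N_p}p-\frac4{p^2}\|\nabla h^{p/2}\|_2^2
  =-N_p'-\vartheta_p(N_p)-\frac1pQ_p(h^{p/2})\le-N_p'-\vartheta_p(N_p).
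\]
By \eqref{Aprime} this means that $\partial_tA_p\le-pqA_p'$. Hence
$\partial_t\cF_0\le A_2-(A_2-A_1)=0$. The solution has a uniform Gaussian upper
bound and converges to $G$. By dominated convergence $\cF_0$ is continuous at
$t=0$ and tends to $\cF_0(G)=0$ as $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{compact}]
The sequence is tight and bounded. Any weak limit $\tilde h$ has mass one and
satisfies $k_{\tilde h}\le k_h$. Along the corresponding subsequence
$L(\tilde h)\le\liminf L(h_j)\le L(h)$, because the part of $L$ containing $l_-$
converges and the other part is lower semicontinuous. Let $h^\sharp$ be the radial
nonincreasing rearrangement of $\tilde h$. We write
$l=\frac12\int_0^\infty(e^{-\lambda}-e^{-\lambda|X-X'|^2})\dd\lambda/\lambda$ and
apply the strict Riesz inequality \cite[Theorem~3.9]{LL} to each Gaussian kernel.
This gives $L(\tilde h)\ge L(h^\sharp)$, with equality only if $\tilde h$ is a
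translate of $h^\sharp$. By Newton's theorem
\[
  L(h^\sharp)-L(h)=\frac12\int_0^\infty\bigl(k_h^2-k_{\tilde h}^2\bigr)\frac{\dd s}s\ge0.
\]
All these inequalities are thus equalities, and $\tilde h$ is a translate of $h$.
The hypothesis on $k_{h_j}$ gives $\limsup\|h_j\|_2\le\|h\|_2$. So the convergence
is strong in $L^2$, and in $L^1$ by tightness.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{arnold}]
In the variable $s=\rho^2/4$, the two terms in the first assertion have
derivatives $\mp(1-e^{-s})/s$. Differentiating their sum shows that $\partial_1G$
and $\partial_2G$ lie in the kernel of the quadratic form
$\mathsf E(v)=\frac12\|v\|_\Phi^2+L(v)$. By \cite[Section~2]{GS3}, see also
\cite[Proposition~4.5]{GS}, we have $\mathsf E(v_0)\ge c\|v_0\|_\Phi^2$ whenever
$\int v_0\dd X=0$ and $\int Xv_0\dd X=0$. Write $v=v_0+\gamma G+b\cdot\nabla G$
with such a function $v_0$ and with $\gamma=\int v\dd X$. Then
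$\mathsf E(v)=\mathsf E(v_0+\gamma G)\ge c\|v_0\|_\Phi^2-C\gamma^2$, while
$|b|\le C|\int v\nabla G\dd X|+C\|v_0\|_\Phi$. The lemma follows.
\end{proof}

\end{document}
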